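\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\bP}{\mathbb P}
\newcommand{\tto}{\dashrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\operatorname{Ind}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfc}{\mathsf c}

\title[Algebraically independent dynamical degrees]{Birational maps with algebraically independent dynamical degrees}
\author{Claude}
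\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $d\ge3$ we construct a birational selfmap of $\bP^d$ whose $d-1$ intermediate dynamical degrees are algebraically independent over $\Q$. For $d=3$ the map has rational coefficients. The proof combines a degeneration argument with Liouville estimates for zeros of gap series.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f\colon\bP^d\tto\bP^d$ be a birational map over $\C$, and let $\deg_p(f)$ be the degree of the image of a general $p$-dimensional linear subspace. The \emph{dynamical degrees} of $f$ are the numbers
\[
\lambda_p(f):=\lim_{n\to\infty}\deg_p(f^n)^{1/n},\qquad 0\le p\le d.
\]
They exist and are invariant under birational conjugacy~\cite{DS05}. We have $\lambda_0=\lambda_d=1$, and the other $d-1$ degrees are called \emph{intermediate}.

When $d=2$, the number $\lambda_1(f)$ is an algebraic integer~\cite{DF01}. Building on the non-invertible examples of~\cite{BDJ20}, Bell, Diller, Jonsson and Krieger~\cite{BDJK24} showed that $\lambda_1(f)$ can be transcendental for every $d\ge3$. They asked whether all the intermediate degrees can be transcendental at once. Sugimoto~\cite{Sug25} proved that they can when $d\ge6$, by taking products of a threefold map from~\cite{Sug24}, its inverse, and an identity map. The intermediate degrees of his examples are $\lambda$, $a\lambda$ and $\lambda^2$ with $a$ algebraic, so they generate a field of transcendence degree one. To our knowledge the cases $d=3,4,5$ have remained open, and no rational map was known to have two algebraically independent dynamical degrees. Our main result is the following.

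\begin{theorem}\label{thm:main}
For every $d\ge3$ there is a birational map $f\colon\bP^d\tto\bP^d$ such that $\lambda_1(f),\dots,\lambda_{d-1}(f)$ are algebraically independent over $\Q$. If $d=3$, then $f$ can be chosen with rational coefficients.
\end{theorem}

Both the range of dimensions and the transcendence degree are best possible. For $d\ge4$ our maps have transcendental coefficients, but the case $d=3$ already answers the question of~\cite{BDJK24} over $\Q$ in all dimensions.

\begin{corollary}\label{cor:main}
For every $d\ge3$ there is a birational selfmap of $\bP^d$, defined over $\Q$, all of whose intermediate dynamical degrees are transcendental.
\end{corollary}

Theorem~\ref{thm:main} cannot be proved by taking products. If $f$ preserves a fibration over a base of dimension $k$, with $0<k<d$, then the product formula of~\cite{DN11} shows that some $k$ of the ratios $\lambda_p/\lambda_{p-1}$ have product $1$. So we must compute all the dynamical degrees of a map with no invariant fibration.

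The answer involves a gap series. Given an integer $T\ge3$, put $T_0=T$ and $T_{j+1}=T_j+2T_j^d$, and set
\begin{equation}\label{eq:N}
N_{2j+1}=T_j+T_j^d-T-1,\qquad N_{2j+2}=T_{j+1}-T-1,\qquad \Phi_T(z)=\sum_{j\ge1}z^{N_j}.
\end{equation}

\begin{theorem}\label{thm:formula}
Fix $d\ge3$. There are distinct rational functions $\Psi_1,\dots,\Psi_{d-1}\in\Q(z)$ with the following property. For every large enough $T$ there is a birational map $f\colon\bP^d\tto\bP^d$, defined over $\Q$ if $d=3$, such that for $1\le p\le d-1$ the number $\lambda_p(f)^{-1}$ lies in $(0,1)$ and is a simple zero of $\Phi_T-\Psi_p$.
\end{theorem}

The gaps in $\Phi_T$ are long enough that the arithmetic part of the proof is elementary.

\begin{theorem}\label{thm:gap}
Let $N_1<N_2<\cdots$ be positive integers with $\limsup\log N_{j+1}/\log N_j>m$, and let $\Phi(z)=\sum z^{N_j}$. Let $\Psi_1,\dots,\Psi_m\in\Q(z)$ be distinct, and let $z_i\in(0,1)$ be a simple zero of $\Phi-\Psi_i$. Then $z_1,\dots,z_m$ are algebraically independent over $\Q$.
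\end{theorem}

The examples in~\cite{BDJ20,BDJK24} owe their transcendence to an irrational rotation, and the proofs rest on the Subspace Theorem; see~\cite{Ngu26} for recent developments of that method. Our mechanism is different. We use coordinates $(t,w,s,y)$ on $(\bP^1)^3\times\bP^{d-3}$. The map acts on the divisor $s=0$ by $(t,w)\mapsto(t+1,w+1)$, and on $s=\infty$ by $(t,w)\mapsto(t+1,w-1)$. One exceptional divisor is contracted into $s=0$. Its orbit climbs until it meets the curve $w=(t-w)^d$, where it passes through the indeterminacy set and reappears on $s=\infty$. It then descends to $w=0$, switches back, and repeats, like a machine with two counters. The switches occur at the times $N_j$, and each lowers the degrees of index $p\le d-2$. A second orbit does the same for $f^{-1}$ and accounts for $p=d-1$. Most of the work goes into showing that nothing else lowers the degrees.

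Several ingredients come from earlier work. Computing degrees from orbits of exceptional divisors goes back to~\cite{DF01,BK04}, and the passage from a recurrence to a power series equation follows~\cite{BDJ20,BDJK24}. Degenerating a generic linear map to obtain transversality is a standard device; compare~\cite{Vig14}. Theorem~\ref{thm:gap} adapts to zeros the classical argument for values of gap series at algebraic points~\cite{BW80,Amo85}. Corollary~\ref{cor:main} uses the same product with an identity map as~\cite{Sug25}.

Unlike that of~\cite{BDJK24}, our construction needs characteristic zero, and we leave the following open.

\begin{question}
Does Theorem~\ref{thm:main} hold over $\Q$ when $d\ge4$? Does it hold in positive characteristic?
\end{question}

In \S\ref{sec:background} we collect facts about cycles. In \S\ref{sec:maps} we define the maps and follow their exceptional divisors, and in \S\ref{sec:chains} we prove the dimension estimate needed when $d\ge4$. Theorems~\ref{thm:formula} and~\ref{thm:gap} are proved in \S\ref{sec:formula} and \S\ref{sec:gap}, and \S\ref{sec:conclusion} concludes.

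\section{Chains, cycles and reduction}\label{sec:background}

Throughout, $e=d-3$ and
\[
X=\bP^1_t\times\Sigma\times Y,\qquad \Sigma=\bP^1_w\times\bP^1_s,\qquad Y=\bP^e.
\]
Since $X$ is rational, we may construct our maps on $X$. We call $t$ the \emph{time}. A \emph{line} in $\Sigma$ is a curve on which $w$ or $s$ is constant.

\subsection{Chains}
A birational map $g\colon X\tto X$ has a closed graph $\Gamma_g$ and an indeterminacy set $\ind(g)$. It is \emph{singular} at $x$ if it is not a local isomorphism there. Given birational maps $g_0,g_1,\dots$, a \emph{chain} is a sequence $(x_c,\dots,x_{n+1})$ with $(x_i,x_{i+1})\in\Gamma_{g_i}$ for all $i$. Its \emph{start} is $x_c$. For a family $W$ of chains, $\hat W\subset X\times X$ is the set of pairs $(x_c,x_{n+1})$.

We use Kleiman's theorem~\cite{Kle74}: in a homogeneous variety, a general translate of a subvariety meets a given subvariety in the expected dimension, if at all.

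\subsection{Cycles}\label{sec:cycles}
Numerical classes of $p$-cycles on $X$ have a basis $[I,j]$, where $I\subset\{t,w,s\}$, $0\le j\le e$ and $|I|+j=p$. Here $[I,j]$ is the product of the factors $\bP^1$ named in $I$, points in the other factors $\bP^1$, and a $j$-plane in $Y$. We write $H_t,H_w,H_s,H_Y$ for the hyperplane classes.

Let $g_*$ be the action of $\Gamma_g$ on these classes. Let $V$ be a $p$-dimensional subvariety not contained in the singular set of $g$, with strict transform $g(V)$. By refined intersection theory~\cite[Chapters 8 and 16]{Ful98},
\begin{equation}\label{eq:excess}
g_*[V]-[g(V)]\ \text{ is supported on the total transform of }V\cap\ind(g).
\end{equation}
For a general translate of $[I,j]$ that total transform has dimension less than $p$, so $g_*$ can be computed on such translates.

Suppose that $g$ changes one coordinate $x'\in\{t,w,s\}$ by a M\"obius transformation depending on the others. If $x'\in I$, then $g_*$ fixes $[I,j]$. Otherwise the image of a general translate is the graph of a rational function. Its class is $[I,j]$ plus one term for each \emph{move} $x\to x'$ or $Y\to x'$. The first replaces $x\in I$ by $x'$, and the second adds $x'$ to $I$ and lowers $j$ by one. The weight of a move is the degree of the function in $x$ or in $y$. The same holds if $t$ and $w$ are both changed by transformations depending only on $s$.

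Suppose instead that $g$ acts on $Y$ by $\diag(t-c_0,\dots,t-c_e)$, with the $c_i$ distinct. Then the only move is $t\to Y$, and its weight is the new value of $j$, this being the degree of the determinant of a $j\times j$ linear pencil.

\subsection{Reduction}\label{sec:red}
Let $\K$ be an algebraic closure of $\C(\eps)$, with a valuation extending the $\eps$-adic one. Points of $X(\K)$ reduce to points of $X(\C)$. A closed irreducible subvariety of a power of $X_\K$ reduces to a closed set of the same pure dimension, and reduction commutes with projections. As $\K\cong\C$ and degrees are defined algebraically, it suffices to construct our maps over $\K$. We say that a set of complex points has dimension at most $m$ if it lies in a countable union of varieties of dimension at most $m$.

\section{The birational maps}\label{sec:maps}

\subsection{Definition}\label{sec:def}
Put $t_+=T+1$ and $t_-=\frac13-T$, and let
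\begin{gather*}
v=s^2+s^{-2},\qquad r=\frac{1-s^2}{1+s^2},\qquad E_\pm=\frac{(t-t_\pm)v}{(t-t_\pm)v+1},\\
R=\frac{R_0}{R_\infty}=\frac{w^2\,(w+t-t_+-1)\,(w+t-\frac12)^{4d-1}}{\bigl(w-(t-w)^d\bigr)^2\bigl(w-(\frac13-t-w)^d\bigr)^2}.
\end{gather*}

Suppose first that $d\ge4$. Choose $\kappa,\kappa',q_1,q_2\in\C$ and $P,P'\in\mathrm{GL}_{e+1}(\C)$ so that these numbers and the matrix entries are algebraically independent over $\Q$. Let $J_i$ be a non-zero nilpotent $2\times2$ matrix over $\Q(q_i)$ whose kernel is $q_i\in\bP^1$. Set
\[
\ell_0=y_1+\dots+y_e,\qquad \ell_1=y_0+\dots+y_e,\qquad \rho=\kappa'\ell_0/\ell_1,
\]
and $M(t)=\diag(t-t_--i\kappa)_{0\le i\le e}$. Note that $\rho$ vanishes at $o=[1:0:\dots:0]$, which is the kernel of $M(t_-)$. We define seven birational maps, listing only the coordinates that change:
\begin{align*}
\alpha&\colon\ w\mapsto1+(E_+/E_-)(w-1)+E_+^2E_-r,\\
\beta&\colon\ s\mapsto sR,\\
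\gamma&\colon\ t\mapsto t+\eps^2/v,\quad w\mapsto(I+\eps J_1/v)(I+\eps J_2/v)\cdot w,\\
\tau&\colon\ t\mapsto t+1,\\
\eta&\colon\ s\mapsto s(w-1-\rho),\\
\mu&\colon\ y\mapsto M(t)y,\\
\Lambda&\colon\ y\mapsto P\diag(1,\eps,\dots,\eps^e)P'y.
\end{align*}
When $d=3$ we keep $\alpha,\beta,\tau$, take $\rho=t-t_-$ in $\eta$, let $\gamma$ be $t\mapsto t+1/v$, and let $\mu=\Lambda=\mathrm{id}$. In all cases
\[
f:=\Lambda\circ\mu\circ\eta\circ\tau\circ\gamma\circ\beta\circ\alpha.
\]
Let $g_0=\alpha,g_1=\beta,\dots$ be the periodic sequence of factors. To go backward we use the conjugate $f_-:=\alpha\circ f^{-1}\circ\alpha^{-1}$ of $f^{-1}$, whose factors are applied in the order $\alpha^{-1},\Lambda^{-1},\mu^{-1},\dots,\beta^{-1}$.

The singular set of each factor, and of its inverse, is a union of \emph{exceptional divisors}:
\begin{itemize}
\item for $\alpha$, the divisors $A_\pm:=\{t=t_\pm\}$, $\{(t-t_\pm)v=-1\}$ and $\{s^2=-1\}$;
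\item for $\beta$, the zeros and poles of $R$;
\item for $\gamma$, the divisor $\{v=0\}$;
\item for $\eta$, the divisors $\{w=1+\rho\}$, $\{w=\infty\}$ and $\{\rho=\infty\}$;
\item for $\mu$, the divisors $\{t=t_-+i\kappa\}$.
\end{itemize}
Write $L=\{v=0\}\subset\Sigma$. The following facts are read off from the formulas.

\begin{enumerate}
\item[(F1)] For $t\ne t_\pm$, including $t=\infty$, the map $\alpha$ is singular over only finitely many values of $s$, none of them $0$ or $\infty$. Its coefficients agree to second order with those of $w\mapsto w+1$ at $s=0$, and of $w\mapsto w-1$ at $s=\infty$. For each finite $w$, the image of $w$ has a pole at $s=\sqrt{-1}$.
\item[(F2)] Along the exceptional divisors of $\alpha$ other than $A_\pm$, the term $E_+^2E_-r$ has a pole of higher order than $E_+/E_-$. So both $\alpha$ and $\alpha^{-1}$ contract them into $\{w=\infty\}$.
\item[(F3)] Outside finitely many values of $s$, the graph of $\alpha\colon w\mapsto w'$ is $\{w'=1\}\cup\{w=\infty\}$ at time $t_+$, and $\{w'=\infty\}\cup\{w=1\}$ at time $t_-$.
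\item[(F4)] For each $t$, the map $\beta$ is singular over only finitely many values of $w$, and $R(t,\cdot)$ has a pole at $w=\infty$. Indeed $R(\infty,w)=w^2$. For finite $t$, the function $R$ has no base point at $w=\infty$.
\end{enumerate}

\subsection{Reduction modulo $\eps$}\label{sec:mod}
Let $d\ge4$. Only $\gamma$ and $\Lambda$ involve $\eps$. The graph of $\Lambda$ reduces into $\bigcup_jS_j\times U_j$, where $S_j\subset Y$ is the linear space on which the first $j$ coordinates of $P'y$ vanish, and $U_j$ is spanned by the first $j+1$ columns of $P$. These are independent generic flags, with $\operatorname{codim}S_j=\dim U_j=j$.

The reduction of a point of $\Gamma_\gamma$ preserves $s$ and $y$, and is of one of three types:
\begin{enumerate}
\item[($\gamma$0)] $v\ne0$, and $t,w$ are unchanged;
\item[($\gamma$1)] $v=0$, and $t$ is unchanged;
\item[($\gamma$2)] $v=0$, and either the old $w$ is $q_2$ or the new $w$ is $q_1$.
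\end{enumerate}
Indeed, if $\eps^2/v$ does not reduce to $0$, then $\eps/v$ reduces to $\infty$, and the matrix acting on $w$ reduces to the rank one matrix $J_1J_2$. If $v=0$ already over $\K$, then the type is ($\gamma$2), and the old or the new $t$ is $\infty$.

We will follow generic points of exceptional divisors, extending the valuation to their function fields with $\C(D)$ as the residue field for a divisor $D$. Since the flags are generic, the reduced $y$ avoids $S_1$ on entering $\Lambda$ and leaves as $U_0$. Likewise it avoids $U_{e-1}$ on entering $\Lambda^{-1}$ and leaves as $S_e$. So after the first $\Lambda^{\pm1}$, it enters $\eta$ as $U_0$ and $\eta^{-1}$ as $M(t)^{-1}S_e$, provided $M(t)$ is invertible. Because of the factor $\kappa'$,
\begin{equation}\label{eq:rho}
\text{at all such steps $\rho$ is finite and transcendental over }\Q(t).
\end{equation}

\subsection{Two special divisors}
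The \emph{forward route} is a sequence of points $(t,w,s)$, one for each step, which begins with $(t_+,1,0)$ just after $\beta$. It continues as follows. The factor $\tau$ adds $1$ to $t$. The factor $\alpha$ adds $1$ to $w$ if $s=0$, and subtracts $1$ if $s=\infty$. The factor $\beta$ exchanges $s=0$ and $s=\infty$ whenever $R$ has a zero or pole at $(t,w)$; we call this a \emph{hit}. Nothing else changes.

While $s=0$, the difference $t-w$ keeps a value $T_j$, starting with $T_0=T$. The next hit is at $w=T_j^d$, on a double pole of $R$. Then $w$ descends to the double zero $w=0$, which it reaches at $t=T_{j+1}$. The other factors of $R$ do not vanish on the way, because $t,w\in\Z$, $w\ge0$ and $w+t>t_++1$. So the hits occur $N_1,N_2,\dots$ periods after the start.

The \emph{backward route} begins with $(t_-,1,\infty)$ just after $\eta^{-1}$, and obeys the inverse rules. In the coordinate $\frac13-t$ it has the same shape. It climbs on $s=\infty$ to the other double pole of $R$, and descends on $s=0$ to $w=0$. Since $t\notin\Z$ and $2t\notin\Z$, it meets no other zero or pole. The map $\beta^{-1}$ in the $k$th period of $f_-$, counted from $0$, is applied at $\frac13-t=T+k+1$. So the hits again occur in the periods $N_j$.

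\begin{lemma}\label{lem:route}
Let $x\in A_+$ have generic coordinates $(w,s)$. Assume that $\eta$ is non-singular at the points of the forward route met so far, with $y$-coordinate obtained from that of $x$ by the maps $M(t)$ and $\Lambda$. Then each composite $g_i\circ\dots\circ g_0$, $i\ge1$, is a morphism near $x$ and sends $x$ to the route. The pullback of $s$ or $1/s$ vanishes to order one along $A_+$. At a hit, the pullback of $R$ has a zero or pole of order two.

The assumption holds at the generic point of $A_+$. The same conclusions hold for $f_-$, the backward route and the generic point of $A_-$.
\end{lemma}

\begin{proof}
Let $\xi=t-t_+$. After $\alpha$ we have $w=1+u\xi+O(\xi^2)$, where $u=v(w-1)/E_-$ is evaluated at $x$ and is therefore transcendental. The factor $w+t-t_+-1$ of $R$ is $(u+1)\xi+O(\xi^2)$, so after $\beta$ the coordinate $s$ is $\xi$ times a unit.

Suppose that at some step $s^{\pm1}$ is $\xi$ times a unit, and $(t,w)$ is the point of the route plus $(1,u)\xi+O(\xi^2)$. This persists under $\alpha$ by (F1), under $\gamma$ because $1/v=O(\xi^2)$, and under the other factors away from hits. At a hit, the smooth curve in question has an equation equal to $\xi$ times a unit, as $u$ is transcendental. So $\beta$ changes the order of $s$ from $1$ to $-1$ or back. The assumption on $\eta$ holds for generic $y$, and for $d=3$ it holds because $t_-\notin\Z$.

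For $A_-$ put $\xi=t-t_-$. Then $\alpha^{-1}$ gives $w=1+u\xi+O(\xi^2)$, with $u$ depending non-trivially on $w$. After $\mu^{-1}$ we have $\rho=u'\xi+O(\xi^2)$, with $u'$ independent of $w$; when $d\ge4$ this is because $y$ is sent to $o$. So $\eta^{-1}$ makes $1/s$ equal to $\xi$ times a unit, and we continue as before. The later steps $\eta^{-1}$ are non-singular by~\eqref{eq:rho} if $d\ge4$. If $d=3$, the multiplier $w-1+t_--t$ is positive at those steps.
\end{proof}

\subsection{The other exceptional divisors}
A \emph{plain sequence} is a sequence of maps of $\Sigma$ obtained by applying $\alpha,\beta,\eta,\alpha,\dots$ at consecutive times, with arbitrary finite values of $\rho$, and never applying $\alpha$ at time $t_\pm$. An orbit is \emph{regular} if it meets no indeterminacy point of the factors and never lies on $L$ between $\beta$ and $\eta$, which is where $\gamma$ acts.

\begin{lemma}\label{lem:plain}
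In a plain sequence the following points have regular orbits:
\begin{enumerate}
\item[(a)] a general point of $\Sigma$, of $\{s=0\}$ or of $\{s=\infty\}$, and a general point of $L$ about to enter $\eta$;
\item[(b)] for finite $t$, a point $(\infty,s)$ with $s\ne0$ that is about to enter $\beta$ or $\eta$, and the point $(\infty,\infty)$;
\item[(c)] the image of any line contracted by $\alpha$, $\beta$ or $\eta$, provided that $t$ is transcendental and each $\rho$ is transcendental over $\Q(t)$.
\end{enumerate}
The same holds for the inverse maps, with $s=0$ and $s=\infty$ exchanged, and with $\beta^{-1}$ in place of $\eta$ in (a).
\end{lemma}

\begin{proof}
(a) All singular curves are lines. The lines $s=0,\infty$ are invariant and are not among them. After $\eta$, a component of $L$ has a branch through $(\infty,\infty)$ on which $w$ and $s$ are both non-constant. This persists by (F1) and (F4), so the curve never becomes a line.

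(b) Such a point is sent to $(\infty,\infty)$, which all the maps fix.

(c) By (F2) and (b), we need only consider images $(c,0)$ with $R_0(t,c)=0$ or $c=1+\rho$, and images $(c,\infty)$ with $R_\infty(t,c)=0$. They move by translation. The first kind can become indeterminate only on $R_\infty=0$, and the second only on $R_0=0$ or $w=1+\rho$. The components of $R_0=0$ are affine lines and those of $R_\infty=0$ have degree $d$, so none of the former is a translate of one of the latter. The transcendence assumptions therefore exclude all these events.

The proof for the inverse maps is the same.
\end{proof}

\begin{proposition}\label{prop:divisors}
Let $D$ be an exceptional divisor of a factor of $f$, other than $A_+$ for $\alpha$. Then the forward orbit of the generic point of $D$ never meets the indeterminacy set of the factor applied to it. The same holds for $f_-$, with the exception of $A_-$ for $\alpha^{-1}$.
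\end{proposition}

\begin{proof}
Let $d\ge4$. It suffices to prove that the reduced orbit is regular, for then $\gamma$ acts on it as the identity. The $y$-coordinate was dealt with in \S\ref{sec:mod}. At a step $\eta^{\pm1}$ before the first $\Lambda^{\pm1}$, either $y$ is generic or, just after a contraction by $\mu^{-1}$, it is a coordinate point, where $\rho$ is finite.

If $t$ is generic on the image of $D$, apply Lemma~\ref{lem:plain}(c), or (a) when $D=\{\ell_1=0\}$. The divisors $A_-$ for $\alpha$ and $A_+$ for $\alpha^{-1}$ are sent into $w=\infty$, and (b) applies. The exceptional divisors of $\mu^{\pm1}$ keep $(w,s)$ generic, so (a) applies, except that $\mu$ at time $t_-$ is followed by the case of $A_-$. Finally $\gamma^{\pm1}$ sends $\{v=0\}$ to $t=\infty$, $w=q_1$ or $q_2$. This gives a general point of $L$, and (a) applies again.

For $d=3$ no reduction is needed, since $\gamma$ fixes $(w,s)$, and also fixes $t$ when $s\in\{0,\infty\}$ or $t=\infty$. The proofs of (b) and (c) apply, with the affine line $w=1+t-t_-$ treated like a component of $R_0=0$. The remaining divisors are $\{t=\infty\}$ for $\eta$ and $\{v=0\}$ for $\gamma$. They are sent into $t=\infty$, and at the next $\eta^{\pm1}$ at the latest they arrive at the generic point of $\{s=\infty\}$ or $\{s=0\}$. They stay there.
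\end{proof}

\section{Dimensions of families of chains}\label{sec:chains}

Proposition~\ref{prop:divisors} is enough to follow curves. To follow subvarieties of higher dimension we need the next result. In this section $d\ge4$.

\begin{proposition}\label{prop:chains}
Let $W$ be an irreducible family of chains that start at step $c$.
\begin{enumerate}
\item[(i)] Suppose that $g_c$ is singular at the starts. If $g_c=\alpha$, suppose also that the general start is not in $A_+\setminus\ind(\alpha)$. Then $\dim\hat W<d$, or the starts form a set of dimension at most $1$.
\item[(ii)] Suppose that the starts lie in $\{x\}\times Y$, where $x$ is a point of the forward route about to enter $g_c$. Then $\dim\hat W\le d-2$. If moreover $g_c=\eta$ is singular at the starts, then $\dim\hat W\le d-3$.
\end{enumerate}
\end{proposition}

We will bound the corresponding sets of reduced chains.

\subsection{Segments and records}
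Cut a reduced chain at its steps of type ($\gamma$2), and call the pieces \emph{segments}. Within a segment, the time changes only through $\tau$. Every segment except the first begins on $L$, and every segment except the last ends on $L$. Put $\delta=1$ for a segment that ends at a cut, and $\delta=0$ otherwise.

A \emph{block} is a consecutive pair of steps $\eta,\mu$, or the part of such a pair at an end of the chain. Each step $\Lambda$ has an index $j$ as in \S\ref{sec:mod}. If a block takes $y$ to $y'$, then $y\in U_j$ and $y'\in S_{j'}$. Here $j$ is the index of the preceding $\Lambda$, or $e$ if there is none, and $j'$ is the index of the following $\Lambda$, or $0$ if there is none. A step $\eta$ receives one \emph{mark} for each of $\ell_0,\ell_1$ that vanishes at $y$, except that it receives none when $(t,y)=(t_-,o)$.

There are finitely many patterns of cuts, indices and marks, and we fix one. For a segment, let $b$ be the sum of $j-j'$ over its blocks, and let $k$ be its number of marks. The \emph{record} of the segment consists of its initial time and the pairs $(y,y')$ of its blocks. The sum $\sum b$ over all segments telescopes. Hence the $y$-coordinates at the two ends of the chain, as far as they do not occur in a record, depend on at most $e-\sum b$ parameters.

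A record is \emph{ordinary} if its time is not in $\bar\Q\cup\{\infty\}$ and $\rho$ is transcendental over $\Q(t)$ at each unmarked $\eta$.

\begin{lemma}\label{lem:records}
The records of a segment have dimension at most $1+b-k$. Those that are not ordinary have dimension at most $b-k$, and so do those with time in $t_-+\kappa\Z+\Z$.
\end{lemma}

\begin{proof}
In the variable $\theta=(t-t_-)/\kappa$, the graph of $M$ in $\bP^1\times Y\times Y$ is defined over $\Q$. It has dimension $e+1$, and its fibres over $\bP^1$ have dimension $e$. Each mark lowers both dimensions by one. The only component of a fibre contained in $\ell_0\ell_1=0$ is $\{o\}\times Y$ over $\theta=0$, and it is unmarked.

By Kleiman's theorem, the triples $(\theta,y,y')$ for a block with $k'$ marks have dimension at most $1+j-j'-k'$. For fixed $\theta$ the bound is $j-j'-k'$, unless $\theta$ belongs to a finite set $\Theta$. This set is algebraic over the field generated by $P,P'$. Applying Kleiman's theorem to the individual fibres shows that it does not meet $\Q\cup\{\infty\}$. The same holds for incomplete blocks.

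As $\kappa$ is transcendental over that field, the elements of $t_-+\kappa\Theta$ are pairwise incongruent modulo $\Z$. They are also incongruent to all elements of $\bar\Q$ and of $t_-+\kappa\Z$. So for a fixed initial time, the records have dimension at most $b-k$, or $b-k+1$ if that time is in $t_-+\kappa\Theta+\Z$. This gives the first bound, and the second one for times in $\bar\Q\cup\{\infty\}$ or $t_-+\kappa\Z+\Z$.

Finally, the components of the set of records are defined independently of $\kappa'$. At an unmarked step with $t\ne t_-$, the value $\rho$ is a non-zero multiple of $\kappa'$. Hence on a component where $t$ is not a constant in $\bar\Q\cup\{\infty\}$, each rational polynomial relation between $t$ and $\rho$ defines a proper subvariety.
\end{proof}

\subsection{The coordinates $w$ and $s$}
A reduced chain \emph{passes through $Q$} if it enters $\eta$ at the point $Q=(t_-,1,\infty,o)$. In this subsection we fix a record and consider only segments that do not pass through $Q$.

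\begin{lemma}\label{lem:curves}
Along a part of a segment without marks, the set of points of $\Sigma$ that can be reached from a given point has dimension at most $1$. On entering $\gamma$, it contains no component of $L$. The only possible exception is the initial point $(\infty,0)$ when $\alpha$ is applied at time $t_+$.

If $\alpha$ is not applied at time $t_\pm$, the same holds for the set reached from a line $w=\mathrm{const}$ just after $\eta$.
\end{lemma}

\begin{proof}
Apart from $\alpha$ at time $t_\pm$, each step sends a point or a curve into the union of its strict transform and finitely many lines. The new lines are of the form $s=\mathrm{const}$ for $\alpha$ and ($\gamma$1), and $w=\mathrm{const}$ for $\beta$ and $\eta$.

Call a curve \emph{escaping} if it has a branch on which $w$ is non-constant and tends to $\infty$, while $s$ does not tend to $0$. Lines $s=\mathrm{const}\ne0$ are escaping. By (F1), so is the image under $\alpha$ of a line $w=\mathrm{const}\ne\infty$. The maps $\beta$ and $\eta$ move such a branch to $(\infty,\infty)$, and $\alpha$ keeps it there. By induction, every curve entering $\alpha$ or $\gamma$ is $\{s=0\}$, or a line $w=\mathrm{const}$, or has an escaping branch through $(\infty,\infty)$. None of these is a component of $L$.

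By (F3), $\alpha$ at time $t_+$ sends every curve other than $\{w=\infty\}$ into finitely many lines. At time $t_-$ it does so for every curve other than $\{w=1\}$. The induction therefore continues unless that particular line is present.

The map $\eta$ contracts $\{w=\infty\}$, so this line can enter $\alpha$ only by being blown up from $(\infty,0)$. At finite times, $(\infty,0)$ is reached only from itself. The line $\{w=1\}$ is absent just after $\alpha$ at time $t_--1$. It is not created by the following $\beta$, since $R(t_--1,1)\ne0,\infty$. The next $\eta$ creates it only if $\rho=0$, and only from the point $(1,\infty)$. As this step is unmarked, the chain would pass through $Q$.
\end{proof}

For $S\subset\Sigma$, let $\varphi(S)$ be the dimension of the set of pairs of initial and final values of $(w,s)$, taken over all segments with the given record that begin in $S$.

\begin{corollary}\label{cor:phi}
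Let $S$ be irreducible.
\begin{enumerate}
\item[(W)] We have $\varphi(S)\le\dim S+1-\delta+k$, except possibly for $S=\{(\infty,0)\}$, where $\varphi(S)\le2-\delta$. If $\alpha$ is not applied at time $t_\pm$, then there is no exception, and the marks of the first step may be left out of $k$.
\item[(S)] Suppose that a general point of $S$ has a regular orbit up to the first mark. Suppose also that $\alpha$ is not applied at time $t_+$, nor at time $t_-$ after a mark. Then $\varphi(S)\le\dim S-\delta+k$.
\end{enumerate}
\end{corollary}

\begin{proof}
The final values always lie in a set of dimension $2-\delta$, so (W) is trivial for $k\ge1$. For $k=0$ it follows from Lemma~\ref{lem:curves}. A marked step sends a point into a line $w=\mathrm{const}$, which gives the last assertion of (W).

For (S), consider a general point of $S$. If $k=0$, it has a single final value, which is not on $L$ if the segment ends just before $\gamma$. If $k=1$, its final values have dimension at most $1-\delta$, by the last part of Lemma~\ref{lem:curves}. If $k\ge2$, the trivial bound suffices. The other points of $S$ form a set of smaller dimension, to which we apply (W).
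\end{proof}

Now let the record vary. The \emph{size} of a set of segments is the dimension of the set of triples consisting of a record, an initial value and a final value.

\begin{lemma}\label{lem:size}
A set of segments that do not pass through $Q$ has size at most $3-\delta+b-\sigma$, where:
\begin{enumerate}
\item[(a)] $\sigma=0$ always;
\item[(b)] $\sigma=1$ for segments that begin at a cut, and $\sigma=2$ if moreover $t=\infty$;
\item[(c)] $\sigma=1$ for the first segments of reductions of chains as in Proposition~\ref{prop:chains}(i), if $g_c\ne\gamma$;
\item[(d)] $\sigma=2$ and $\sigma=3$ for the first segments in the two cases of Proposition~\ref{prop:chains}(ii).
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:records}, it suffices to show that
\begin{equation}\label{eq:need}
\varphi\le2-\sigma-\delta+k\ \text{ for ordinary records},\qquad
\varphi\le3-\sigma-\delta+k\ \text{ for the others}.
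\end{equation}
The second bound is also enough for times in $t_-+\kappa\Z+\Z$.

For (a) and (b), use (S) with Lemma~\ref{lem:plain}(a) for ordinary records, and (W) for the others. When $t=\infty$, the record is not ordinary but (S) still applies to $L$.

For (c), the list of exceptional divisors leaves three cases.

\emph{The initial value lies on one of finitely many lines, determined by the record.} This includes starts in $A_+\cap\ind(\alpha)$. For records that are not ordinary, use (W). For an ordinary record whose first step is marked, use (W) with that mark left out. For any other ordinary record, either the initial value is one of finitely many indeterminacy points and (W) applies, or its line is contracted to a point $x$. In the latter case $\varphi\le1+\varphi(\{x\})\le1-\delta+k$, by (S) and Lemma~\ref{lem:plain}(c).

\emph{The first step is $\eta$, with $\ell_1(y)=0$, and the initial value is not on $\{s=0\}\cup\{w=\infty\}$.} If $\ell_0(y)\ne0$, this step collapses $\Sigma$ onto $\{s=\infty\}$. So $\varphi$ exceeds by at most $1$ its value for that line and the remaining $k-1$ marks. Then (S) and (W) give the two bounds in~\eqref{eq:need}. If $\ell_0(y)=0$, the step has two marks. We leave them out of (W) for ordinary records, and use $\varphi\le4-\delta$ for the others.

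\emph{The first step is $\mu$ at a time $t_-+i\kappa$, or $\alpha$ at time $t_-$.} A general point of $\Sigma$ has a regular orbit by Lemma~\ref{lem:plain}(a), or by (F3) and Lemma~\ref{lem:plain}(b) when the time is $t_-$. So (S) gives $\varphi\le2-\delta+k$, as required.

In (d) the time is an integer, and $\alpha$ is not applied at time $t_\pm$. Applying (W) to a point gives $\sigma=2$. Suppose that the first step is a singular $\eta$. If it is marked, we leave out its marks. Otherwise $y$ lies on the hyperplane $(w-1)\ell_1=\kappa'\ell_0$, which is independent of the flags, and this lowers the dimension of the records by one.
\end{proof}

\subsection{Completing the proof}
\begin{proof}[Proof of Proposition~\ref{prop:chains}]
Put $\sigma=1$ in (i), and $\sigma=2$ or $3$ in (ii). Fix a pattern with $m$ cuts.

First consider reduced chains that do not pass through $Q$. By Lemma~\ref{lem:size}, the sizes of their segments add up to at most $3-\sigma+m+\sum b$. This also holds in (i) when $g_c=\gamma$. In that case the first segment is a single point of $\bP^1\times L$, and either it or the second segment has $t=\infty$, which saves one dimension.

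The sets whose sizes we have bounded are defined without reference to $q_1,q_2$. Each cut requires the preceding segment to end at $w=q_2$, or the following one to begin at $w=q_1$. A segment is subject to at most one condition of each kind, and $q_1,q_2$ are algebraically independent over the other constants. So each cut lowers the total by one. Adding the $e-\sum b$ remaining parameters, we find that the endpoints of these chains have dimension at most $d-\sigma$.

Now consider chains that pass through $Q$, and stop them when they first reach it. Since $o\in U_j$ only for $j=e$, the unrecorded $y$-coordinate of the start depends on at most $-\sum b$ parameters. The last segment has time in $t_-+\Z$, so its records have dimension at most $b-k$.

If $m=0$, the initial values that lead to $Q$ have dimension at most $1+k$, since without marks a general point of $\Sigma$ has a general image. So the starts have dimension at most $1$. This case cannot occur in (ii), because $t_-\notin\Z$.

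If $m\ge1$, the last segment begins on $L$. Its initial values have dimension at most $k$, because a plain sequence does not contract a component of $L$. So its size is at most $b$. Let $\sigma'=0$ in (i) and $\sigma'=2$ in (ii). The same count as before bounds the dimension of the starts by
\[
(2-\sigma')+(m-1)+0-m=1-\sigma'.
\]
Thus in (i) the chains through $Q$ have starts of dimension at most $1$, and in (ii) there are no such chains.

Part (ii) now follows from \S\ref{sec:red}. In (i), suppose that $\dim\hat W\ge d$ and that the starts have dimension at least $2$. Some component of the reduction of $\hat W$ then has both properties. Its general point comes from a chain that avoids $Q$, which contradicts the bound $d-1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:formula}}\label{sec:formula}

\subsection{Chains that meet the indeterminacy set}
Let $\Gamma_n\subset X^{n+1}$ be the closure of the set of orbits $(x_0,\dots,x_n)$ along which no step is singular. Let $\mathcal S_n$ be the set of chains $(x_0,\dots,x_{n+1})$ with $(x_0,\dots,x_n)\in\Gamma_n$ and $x_n\in\ind(g_n)$.

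An irreducible family $W\subset\mathcal S_n$ is \emph{standard} if its generic chain has the following form. No step before some step $g_c=\alpha$ is singular, $x_c$ is the generic point of $A_+$, the chain follows the forward route up to $x_n$, and $g_n=\beta$ is a hit, after which $s$ is free. A standard family has dimension $d$.

\begin{proposition}\label{prop:standard}
Let $1\le p\le d-2$, and let $W\subset\mathcal S_n$ be irreducible. If $\dim\hat W\ge d$ and the starts have dimension at least $d-p$, then $W$ is standard.
\end{proposition}

\begin{proof}
Let $c$ be the first step that is singular for the generic chain. Discarding the earlier steps changes neither dimension. If $p=1$, then $x_c$ is the generic point of an exceptional divisor, and we conclude by Proposition~\ref{prop:divisors} and Lemma~\ref{lem:route}.

Let $p\ge2$, so that $d\ge4$. By Proposition~\ref{prop:chains}(i), we have $g_c=\alpha$ and $x_c\in A_+\setminus\ind(\alpha)$. In particular $s\ne0,\infty$ at $x_c$, and $x_{c+2}$ is on the forward route. While the chain stays on the route, its $y$-coordinate determines that of $x_c$. If $\eta$ were singular at such a point, Proposition~\ref{prop:chains}(ii) would give $\dim\hat W\le2+(d-3)$. So this does not happen.

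Applied to $x_{c+2}$, the same proposition gives $\dim\hat W\le h+(d-2)$, where $h$ is the transcendence degree of the coordinates $(w,s)$ of $x_c$. So these are generic. By Lemma~\ref{lem:route}, and because $(x_0,\dots,x_n)\in\Gamma_n$, the chain follows the route up to $x_n$. Hence $g_n$ is a hit. Now $x_c$ determines $x_{n+1}$ up to its coordinate $s$, so $x_c$ is generic in $A_+$.
\end{proof}

\subsection{A recurrence}
Fix $p\le d-2$, and let $V\subset X$ be a general complete intersection of very ample divisors, of dimension $p$. Let $\sfc_n$ be the class of the strict transform $f^n(V)$. Define
\[
F=\Lambda_*\mu_*\eta_*\tau_*\gamma_*\beta_*\alpha_*,\qquad
\sa(\sfc)=\sfc\cdot H_tH_Y^{p-1},\qquad
\sfb=\Lambda_*\mu_*\eta_*\tau_*\gamma_*[\{s\},p-1].
\]
For $p=d-1$ we use that $\lambda_{d-1}(f)=\lambda_1(f_-)$. In this case let $V$ be a general complete intersection curve, and let $\sfc_n=[f_-^n(V)]$. Let $F$ be the product of the actions of the factors of $f_-$ on curves, and put $\sa(\sfc)=\sfc\cdot H_t$ and $\sfb=[\{s\},0]$.

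\begin{proposition}\label{prop:rec}
In all cases
\[
\sfc_{n+1}=F\sfc_n-\sum_{N_j\le n}\sa(\sfc_{n-N_j})\,\sfb.
\]
\end{proposition}

\begin{proof}
Let $p\le d-2$, and let $V_i$ be the strict transform of $V$ after $i$ steps. By Proposition~\ref{prop:standard}, $\mathcal S_i$ is the union of dense open subsets of standard families, which we may take as small as we like, and finitely many families that fail the hypotheses of that proposition. By Kleiman's theorem, the chains in the latter families that start in $V$ have endpoints of dimension less than $p$.

So by~\eqref{eq:excess} we have $[V_{i+1}]=g_{i*}[V_i]$ unless $g_i=\beta$. If $g_i=\beta$, the difference is supported on sets $\{\mathrm{pt}\}\times\bP^1_s\times C$ with $C\subset Y$. It is therefore a multiple of $[\{s\},p-1]$, and we find the coefficient by intersecting with $H_sH_Y^{p-1}$.

Let $\tilde V$ be a resolution of $V$ on which the finitely many maps to the $V_i$ under consideration are morphisms. Call a prime divisor $E\subset\tilde V$ \emph{relevant} if its image in $Y$, at the step in question, has dimension $p-1$. Suppose that a relevant $E$ maps into $\ind(g_i)$, where $g_i$ is $\alpha$, $\beta$ or $\eta$. These maps blow up points to lines in $\Sigma$ and preserve $y$, so the total transform has dimension at least $p$. Hence the chains over $E$ belong to a standard family. That is, $E$ comes from a component of a transverse intersection of $V_c$ with $A_+$, for an earlier step $g_c=\alpha$, and Lemma~\ref{lem:route} applies at its generic point. We say that $E$ \emph{enters at step $c$}.

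Conversely, suppose that a relevant $E$ maps into $A_+$ at a step $g_c=\alpha$. Its image is carried to the forward route and along it until it falls into an indeterminacy set, which happens at the first hit at the latest. So $E$ enters at some step. That step is $c$, since no earlier step is singular for a standard chain and $A_+$ is not met again along the route. Therefore
\begin{equation}\label{eq:count}
\sum_{E\text{ enters at step }c}E\cdot H_Y^{p-1}=[V_c]\cdot H_tH_Y^{p-1}.
\end{equation}

Now let $g_i=\beta$, and let $(d_t,d_w)$ be the bidegree of $R$. On $\tilde V$, the pullback of $H_s$ from $V_{i+1}$ equals the pullback of $H_s+d_tH_t+d_wH_w$ from $V_i$, minus the common divisor $Z$ of the numerator and denominator of $sR$. By \S\ref{sec:cycles}, the coefficient we seek is $Z\cdot H_Y^{p-1}$. The divisor $Z$ lies over $\ind(\beta)$, so its relevant components are exactly the divisors that entered $N_j$ periods earlier for some $j$. By Lemma~\ref{lem:route}, each has multiplicity $\min(1,2)=1$. Along the route $y$ changes by linear maps, so~\eqref{eq:count} gives the recurrence.

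For $f_-$ the argument is the same, with $A_-$ in place of $A_+$. A general curve meets exceptional divisors only at general points, so Proposition~\ref{prop:divisors} and Lemma~\ref{lem:route} take the place of Proposition~\ref{prop:standard}.
\end{proof}

\subsection{The equation for $\lambda_p$}
The matrix $F$ and the vectors $\sa,\sfb$ are non-negative, and do not depend on $T$. By \S\ref{sec:cycles}, $F$ has positive diagonal entries and contains the moves
\[
s\to w,\quad w\to s,\quad s\to t,\quad t\to s,\qquad\text{and, if $e>0$,}\quad t\to Y,\quad Y\to s.
\]
Regard $Y$ as $e$ separate sites. A basis vector is then a placement of between $1$ and $d-1$ tokens on a strongly connected directed graph with $d$ sites. Any move can be undone by pushing tokens around a directed cycle, and any two placements on a connected graph are joined by slides along edges. So $F$ is primitive, and it has a simple dominant eigenvalue $\omega>1$. Put
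\[
\psi_p(z)=\sa\bigl((I-zF)^{-1}\sfb\bigr)=\sum_{n\ge0}\sa(F^n\sfb)z^n,\qquad \Psi_p(z)=-\frac1{z\psi_p(z)}\in\Q(z).
\]

\begin{lemma}\label{lem:distinct}
The functions $\Psi_1,\dots,\Psi_{d-1}$ are distinct.
\end{lemma}

\begin{proof}
We have $\psi_{d-1}(0)=0$. For $p\le d-2$ we have $\psi_p(0)=4$, the weight of the move $s\to t$ in $\gamma$.

For $p\le d-2$, the number $\sa(F\sfb)$ is the total weight of the paths from $[\{s\},p-1]$ to $[\{t\},p-1]$ through $\gamma,\eta,\mu,\alpha,\beta,\gamma,\eta,\mu$. No move can occur in the last $\eta$ or $\mu$, since it would leave $s$ occupied or $t$ empty. So a path either never involves $Y$, or uses both $Y\to s$ in the first $\eta$ and $t\to Y$ in the first $\mu$. The last move has weight $p-1$, and the remaining weights do not depend on $p$. Thus $\sa(F\sfb)=c+c'(p-1)$ for constants $c,c'$. When $d\ge4$, the path $s\to t$, $Y\to s$, $t\to Y$, $s\to t$ shows that $c'>0$.
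\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
By Proposition~\ref{prop:rec}, the series $\sfc(z)=\sum\sfc_nz^n$ satisfies
\[
G(z)\sfc(z)=\sfc_0,\qquad\text{where}\quad G(z)=I-zF+z\Phi_T(z)\,\sfb\otimes\sa.
\]
Let $h$ be the degree with respect to an ample class. Then $\lambda_p(f)^{-1}$ is the radius of convergence of
\[
h(\sfc(z))=\frac{h(\adj G(z)\,\sfc_0)}{\det G(z)}.
\]
Choose a closed disc about $0$, of radius less than $1$, which contains $1/\omega$ in its interior and no other zero of $\det(I-zF)$. As $T\to\infty$, we have $\Phi_T\to0$ uniformly on this disc. So for large $T$, the function $\det G$ has exactly one zero $z_p$ there. It is simple and real, and it tends to $1/\omega$.

The matrix $\adj(I-F/\omega)$ has positive entries, by the Perron--Frobenius theorem. Hence the numerator above does not vanish at $z_p$, and $z_p=\lambda_p(f)^{-1}$. Finally,
\[
\det G(z)=z\,\sa\bigl(\adj(I-zF)\sfb\bigr)\cdot\bigl(\Phi_T(z)-\Psi_p(z)\bigr),
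\]
and the first factor does not vanish near $1/\omega$. So $z_p$ is a simple zero of $\Phi_T-\Psi_p$. Together with Lemma~\ref{lem:distinct}, this proves the theorem.
\end{proof}

\section{Proof of Theorem~\ref{thm:gap}}\label{sec:gap}

We use Liouville's inequality~\cite[\S3.5]{Wal00}. Fix $\Pi\in\Z[x_1,\dots,x_m]$. If $\zeta_1,\dots,\zeta_m$ lie in a number field of degree $D$, have absolute logarithmic heights at most $H\ge1$, and $\Pi(\zeta)\ne0$, then $\log|\Pi(\zeta)|\ge-CDH$, where $C$ depends only on $\Pi$.

Choose $\nu>m$ and an infinite set of indices $j$ with $N_{j+1}\ge N_j^\nu$. Below, $j$ is large and belongs to this set, and implied constants do not depend on $j$. Let $\Phi_j=\sum_{i\le j}z^{N_i}$. Then $\Phi_j-\Psi_i$ has a real zero $\zeta_{i,j}$ that tends to $z_i$. Near $z_i$ its derivative is bounded away from $0$ and $\infty$, while $\Phi(z_i)-\Phi_j(z_i)\asymp z_i^{N_{j+1}}$. Hence
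\begin{equation}\label{eq:approx}
|\zeta_{i,j}-z_i|\asymp z_i^{N_{j+1}}.
\end{equation}
Clearing the denominator of $\Psi_i$ shows that $\zeta_{i,j}$ is a root of a non-zero integer polynomial whose degree and sum of absolute values of coefficients are both $O(N_j)$. So $\zeta_{i,j}$ has degree $O(N_j)$ and height $O(\log N_j)$.

We claim that any subfamily of the $z_i$ consisting of distinct numbers is algebraically independent. Otherwise let $\Pi$ be a non-zero integer relation among them of least total degree. For each variable $x_i$ that occurs in $\Pi$, minimality gives $\partial_i\Pi(z)\ne0$. Let $z_*$ be the largest $z_i$ among these variables. By Taylor's formula and~\eqref{eq:approx},
\[
|\Pi(\zeta_{1,j},\dots,\zeta_{m,j})|\asymp z_*^{N_{j+1}}.
\]
In particular this value is non-zero. Liouville's inequality now gives $N_{j+1}=O(N_j^m\log N_j)$, which contradicts $\nu>m$.

Applied to a single number, the claim shows that each $z_i$ is transcendental. If $z_i=z_{i'}$ with $i\ne i'$, this number would be a zero of the non-zero function $\Psi_i-\Psi_{i'}\in\Q(z)$. So the $z_i$ are distinct, and the claim applies to all of them. \qed

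\section{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{eq:N}, the ratio $\log N_{2j+1}/\log N_{2j}$ tends to $d$. Take $f$ as in Theorem~\ref{thm:formula}, and apply Theorem~\ref{thm:gap} with $m=d-1$ and $z_p=\lambda_p(f)^{-1}$.
\end{proof}

For $d=3$ the example is explicit apart from the choice of a large integer $T$. With $\alpha$ and $\beta$ as in \S\ref{sec:def}, it is the selfmap $f=\vartheta\circ\beta\circ\alpha$ of $(\bP^1)^3$, where
\[
\vartheta(t,w,s)=\bigl(t',\,w,\,s(w-1-t'+t_-)\bigr),\qquad t'=t+1+\frac{s^2}{1+s^4}.
\]

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $f$ be this map, and consider $f\times\mathrm{id}$ on $(\bP^1)^3\times\bP^{d-3}$. By the product formula~\cite{DN11}, its $p$th dynamical degree is the maximum of $\lambda_i(f)$ over $0\le i\le3$ with $0\le p-i\le d-3$. For $1\le p\le d-1$, this range contains $1$ or $2$. So the maximum is $\lambda_1(f)$ or $\lambda_2(f)$, and both are transcendental.
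\end{proof}

\end{document}
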